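\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cE}{\mathcal E}
\newcommand{\cM}{\mathcal M}
\newcommand{\cS}{\mathcal S}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[A non-local inequality and blow-up for bosons]{A non-local inequality and finite time blow-up for the Landau equation for bosons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Landau equation with Coulomb interaction and Bose--Einstein statistics blows up in finite time. On $\T^3$, every smooth solution whose energy lies below the critical energy for condensation has a finite life span. No symmetry or spatial homogeneity is assumed, and a self-consistent field of either sign is allowed. For a repulsive or vanishing field the threshold is sharp. The proof rests on a new non-local inequality. If $f\ge0$ has mass $\rho$ and thermal energy $e\le\tau c_*\rho^{5/3}$, where $\tau<1$ and $c_*$ is the Bose--Einstein constant, then
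$$
\int_{\R^3}dv~f^2+c(\tau)\frac{\rho^{7/2}}{e^{3/2}}
\le\int_{\R^3}dv~\big(a^{ij}*[f(1+f)]\big)\frac{\partial_if\,\partial_jf}{f(1+f)},
$$
where $a^{ij}$ is the Landau kernel.
\end{abstract}

\maketitle

\section{Introduction}

Our subject is the Landau equation with Coulomb interaction, quantum statistics and a self-consistent field:
\begin{equation}\label{model}
\partial_tf+v\cdot\nabla_xf+E\cdot\nabla_vf=\cQ(f),\qquad f(0,x,v)=f_0(x,v)\ge0.
\end{equation}
Here $x\in\T^3=\R^3/\mathbb Z^3$ and $v\in\R^3$. We write $\partial_i=\partial/\partial v_i$ and sum over repeated indices. The collision operator is
$$
\cQ(f)=\partial_i\int_{\R^3}dv_*~a^{ij}(v-v_*)\big\{g(v_*)(\partial_jf)(v)-g(v)(\partial_jf)(v_*)\big\},
$$
where
$$
g=f(1+\eps f),\qquad a^{ij}(v)=\frac1{8\pi|v|}\Big(\delta_{ij}-\frac{v_iv_j}{|v|^2}\Big).
$$
The particles are classical if $\eps=0$, fermions if $\eps<0$, and bosons if $\eps>0$. The field is given by
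$$
E=-\kappa\nabla_x(-\triangle_x)^{-1}\Big(\rho-\int_{\T^3}dx~\rho\Big),\qquad\rho=\int_{\R^3}dv~f.
$$
It is electric if $\kappa>0$, gravitational if $\kappa<0$, and absent if $\kappa=0$.

Smooth solutions conserve the mass $M=\iint f$, the momentum $\iint vf$, and the energy
$$
H=K+\kappa W(\rho),\qquad K=\iint dx\,dv~|v|^2f,\qquad W(n)=\Big\|n-\int_{\T^3} n\Big\|_{\dot H^{-1}}^2.
$$
By Galilean invariance we always take the total momentum to be zero.

With $G(v)=\frac1{4\pi|v|}$ one has $\partial_ja^{ij}=\partial_iG$, and therefore
\begin{equation}\label{nondiv}
\cQ(f)=(a^{ij}*g)\,\partial_i\partial_jf+\eps\big(\partial_iG*f^2-2f\,\partial_iG*f\big)\partial_if+f^2(1+\eps f).
\end{equation}
The basic question is whether the non-local diffusion in \eqref{nondiv} can hold back the reaction term. Krieger and Strain \cite{KS} isolated it in the model $\partial_tu=(G*u)\triangle u+\alpha u^2$. Gressman, Krieger and Strain \cite{GKS} obtained global radial decreasing solutions of this model for $\alpha<74/75$, by means of a family of non-local inequalities. For the Landau kernel, one member of their family reads
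\begin{equation}\label{gks}
\int_{\R^3}dv~f^2\le\int_{\R^3}dv~(a^{ij}*f)\frac{\partial_if\,\partial_jf}f .
\end{equation}
The case $\alpha=1$ was later settled in \cite{GG,BJ}. For \eqref{model} itself the question has been answered in two cases.

\begin{theorem}[\cite{GS}, \cite{GH}]\label{thm:old}
Let $\kappa=0$.
\begin{enumerate}
\item If $\eps=0$, and $f_0$ is smooth, independent of $x$ and bounded by a Maxwellian, then \eqref{model} has a global smooth solution.
\item If $\eps=-1$, and $0\le f_0\le1$ decays rapidly in $v$ and stays away from $0$ and $1$ on some ball, then \eqref{model} has a global solution which is smooth for $t>0$.
\end{enumerate}
\end{theorem}

Singularities have been constructed for modified operators. Chen \cite{Chen} slightly increases the reaction term, and \cite{BCGJVY} replaces the Coulomb kernel by a very hard potential.

We treat the remaining statistics, $\eps>0$. This case is used, for example, to describe the relaxation of self-gravitating bosonic dark matter \cite{LPT}. Replacing $f$ by $\eps f(\eps t,x,v/\eps)$ and adjusting $\kappa$, we assume from now on that $\eps=1$. Set
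$$
c_*=\frac{3\,\zeta(5/2)}{2\pi\,\zeta(3/2)^{5/3}},\qquad
H_c(M)=\inf\Big\{c_*\int_{\T^3}n^{5/3}+\kappa W(n):\ n\ge0,\ \int_{\T^3} n=M\Big\}.
$$
For $\kappa\ge0$, Jensen's inequality gives $H_c(M)=c_*M^{5/3}$. This is the critical energy for Bose--Einstein condensation. Let $\cS$ be the space of smooth functions on $\T^3\times\R^3$ for which all the norms
$$
\|f\|_{k,m}=\max_{|\alpha|\le k}\ \sup_{x,v}\ \la v\ra^m|\partial^\alpha_{x,v}f|,\qquad\la v\ra=\sqrt{1+|v|^2},
$$
are finite. Our main theorem is the following.

\begin{theorem}\label{thm:main}
Let $\kappa\in\R$, and let $0\le f_0\in\cS$ have mass $M>0$ and energy $H$. Then \eqref{model} has a unique maximal solution $0\le f\in C^1([0,T_*);\cS)$. If
$$
H<H_c(M),
$$
then $T_*<\infty$. More precisely:
\begin{enumerate}
\item Let $\kappa\ge0$ and $H/H_c\le\tau<1$. Then $T_*\le C(\tau)(H/H_c)^{21/10}$. The threshold is sharp: for each $H>H_c(M)$ there is a stationary solution in $\cS$ with mass $M$ and energy $H$.
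\item Let $\kappa<0$. Then $T_*$ is bounded in terms of $M$, $H$ and $\kappa$ only.
\item Suppose also that $f_0>0$. Then $\|f(t)\|_{0,4}$ is unbounded as $t\uparrow T_*$. If moreover $\kappa=0$, then
$$
1+\|f(t)\|_{L^\infty}\ge\big(2(T_*-t)\big)^{-1/2},\qquad0\le t<T_*.
$$
\end{enumerate}
\end{theorem}

Spatially homogeneous solutions are included. For instance, a Maxwellian is stationary when $\eps=0$. When $\eps=1$ it blows up as soon as its maximum exceeds $\zeta(3/2)^{5/2}\zeta(5/2)^{-3/2}\approx7.1$.

We know of no earlier blow-up theorem for \eqref{model} with $\eps>0$, even for homogeneous radial solutions. The closest results concern other equations for bosons, in the homogeneous setting. Escobedo and Vel\'azquez \cite{EV1,EV2} proved blow-up for radial solutions of the hard sphere Boltzmann--Nordheim equation, including all those below the critical temperature. Toscani \cite{T} proved blow-up at large mass for the Kaniadakis--Quarati equation, a local Fokker--Planck model. Theorem \ref{thm:main} does not decide the inhomogeneous problem for $\eps=0$, and we do not continue the solution past $T_*$.

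For a function $f\ge0$ of $v$ alone, define the mass and the thermal energy by
$$
\rho=\int_{\R^3}dv~f,\qquad e=\min_{u\in\R^3}\int_{\R^3}dv~|v-u|^2f.
$$
Theorem \ref{thm:main} comes from the fact that the bosonic analogue of \eqref{gks} gains an extra term below the critical temperature. If $\tau<1$ and $e\le\tau c_*\rho^{5/3}$, then
\begin{equation}\label{mainineq}
\int_{\R^3}dv~f^2+c(\tau)\frac{\rho^{7/2}}{e^{3/2}}\le\int_{\R^3}dv~(a^{ij}*g)\frac{\partial_if\,\partial_jf}g,\qquad g=f(1+f).
\end{equation}
Thus a cold gas produces entropy at a definite rate, while its entropy is bounded in terms of its energy. Since \eqref{mainineq} applies at each point $x$ separately, no control of the spatial structure of the solution is needed.

Section \ref{sec:entropy} relates \eqref{mainineq} to the entropy, and Section \ref{sec:const} shows that $c_*$ cannot be increased. We prove \eqref{mainineq} in Section \ref{sec:ineq} and deduce the bounds on $T_*$ in Section \ref{sec:impl}. Section \ref{sec:local} contains the local theory and the proof of part (3).

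\subsection{Computations regarding the entropy}\label{sec:entropy}
Since $-\partial_i\partial_ja^{ij}=\delta_0$, two integrations by parts give
\begin{equation}\label{delta}
\iint dv\,dv_*~a^{ij}(v-v_*)(\partial_ip)(v)(\partial_jq)(v_*)=\int dv~pq
\end{equation}
for Lipschitz functions $p,q$ which decay rapidly together with their gradients. This is the identity behind the inequalities of \cite{GKS}.

Let $f\ge0$ be a Schwartz function of $v$. Put $\xi=\nabla f/\sqrt g$, with $\xi=0$ where $f=0$. Taylor's formula and $f\ge0$ give
$$
|\nabla f(v)|^2\le Cf(v)\Big(f(v)+\sup_{|w-v|\le1}|\nabla^2f(w)|\Big),
$$
so $\xi$ is bounded and decays rapidly. A star will denote evaluation at $v_*$. The entropy production is
\begin{equation}\label{Ddef}
D(f)=\frac12\iint dv\,dv_*~a^{ij}(v-v_*)\Phi_i\Phi_j,\qquad\Phi=\sqrt{g_*}\,\xi-\sqrt g\,\xi_*.
\end{equation}
Expanding the square and using \eqref{delta}, we find
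\begin{equation}\label{Dexp}
D(f)=\int dv~(a^{ij}*g)\xi_i\xi_j-\int dv~f^2.
\end{equation}
So \eqref{mainineq} is a lower bound for $D$.

Let $s(f)=(1+f)\log(1+f)-f\log f\ge0$, so that $s''=-1/g$. For a solution of \eqref{model}, set $S(t)=\iint dx\,dv~s(f)$. Then
\begin{equation}\label{Hthm}
S(t_2)-S(t_1)=\int_{t_1}^{t_2}dt\int_{\T^3}dx~D\big(f(t,x,\cdot)\big).
\end{equation}
To see this, write $\cQ(f)=\partial_i\{(a^{ij}*g)\partial_jf-g\,\partial_iG*f\}$, multiply \eqref{model} by $s'(f+\eta)$, and integrate. As $\eta\downarrow0$, dominated convergence and \eqref{Dexp} give \eqref{Hthm}.

Finally, for $\beta>0$, maximizing over $f\ge0$ gives $s(f)-\beta|v|^2f\le-\log(1-e^{-\beta|v|^2})$. Hence $S\le\beta K+C\beta^{-3/2}$, and optimizing in $\beta$ yields
\begin{equation}\label{Sbound}
0\le S\le CK^{3/5}.
\end{equation}

\subsection{The constant in the inequality}\label{sec:const}
The Bose--Einstein distributions are
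\begin{equation}\label{BE}
\mu(v)=\frac{ze^{-\beta|v-u|^2}}{1-ze^{-\beta|v-u|^2}},\qquad0<z\le1,\quad\beta>0,\quad u\in\R^3.
\end{equation}
Let $L_p(z)=\sum_{k\ge1}k^{-p}z^k$. Summing the geometric series, we find that $\mu$ has
$$
\rho=\Big(\frac\pi\beta\Big)^{3/2}L_{3/2}(z),\qquad\frac e{\rho^{5/3}}=\frac3{2\pi}\,\frac{L_{5/2}(z)}{L_{3/2}(z)}\,L_{3/2}(z)^{-2/3}.
$$
We have $zL_p'=L_{p-1}$ and $L_{3/2}^2\le L_{5/2}L_{1/2}$, so $L_{5/2}/L_{3/2}$ is decreasing. Thus $e/\rho^{5/3}$ decreases from $\infty$ to $c_*$ as $z$ goes from $0$ to $1$. In particular,
\begin{equation}\label{BEbound}
e\ge c_*\rho^{5/3}\quad\text{for every distribution of the form \eqref{BE}}.
\end{equation}
For $z<1$, the function $\mu$ is Schwartz and $\nabla\mu=-2\beta(v-u)\mu(1+\mu)$. Since $a^{ij}(v)v_j=0$, it follows that $D(\mu)=0$ and $\cQ(\mu)=0$. These distributions realize every pair $(\rho,e)$ with $e>c_*\rho^{5/3}$. Hence \eqref{mainineq} fails for all $\tau>1$, and the last assertion in part (1) of Theorem \ref{thm:main} holds.

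\section{The non-local inequalities}\label{sec:ineq}

In this section $f\ge0$ is a non-zero Schwartz function on $\R^3$, and $C$ denotes absolute constants. The first inequality says that mass cannot concentrate without a large entropy production. It holds at every temperature.

\begin{theorem}\label{thm:conc}
Let $\Lambda\ge1$ and $R^3\ge\rho/\Lambda$. For every measurable set $U\subset\{f>\Lambda\}$ of diameter at most $R$,
$$
\Big(\int_Udv~f\Big)^2\le CR^2|U|^{1/3}\big(D(f)+\Lambda\rho\big).
$$
\end{theorem}

The second is \eqref{mainineq}.

\begin{theorem}\label{thm:ineq}
For each $\tau<1$ there is $c(\tau)>0$ such that $e\le\tau c_*\rho^{5/3}$ implies
$$
D(f)\ge c(\tau)\rho^{7/2}e^{-3/2}.
$$
\end{theorem}

The quantity $\rho^{7/2}e^{-3/2}$ also appears in Toscani's argument \cite{T}, as a lower bound for $\int|v|^2f^2$. In his model the weight $|v|^2$ is built into the equation, and $|v|^{-2}$ is locally integrable. The Landau operator is translation invariant and has no such weight. The next lemma produces a substitute, which will be generated by $f$ itself.

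\begin{lemma}\label{lem:geom}
Let $\psi:\R^3\to[0,1]$ be Lipschitz and compactly supported, with $|\{\psi>0\}|\le2R^3$. Define
$$
\cE(w)=\int dv~a^{ij}(v-w)\partial_i\psi\,\partial_j\psi=\frac1{8\pi}\int dv~\frac{|(v-w)\times\nabla\psi|^2}{|v-w|^3}.
$$
If $V\subset\{\psi=1\}$ is measurable, has diameter at most $R$, and $\cE\le\lambda$ on $V$, then
$$
|V|\le CR^3\lambda^{3/2}.
$$
\end{lemma}

The idea is that $\cE(w)$ measures how far $\psi$ is from being radial about $w$. Rotations about two different centres generate all translations, so $\psi$ cannot be nearly radial about two distant points.

\begin{proof}
We may assume that $\ell=|V|^{1/3}>0$. Choose two points of $V$ whose distance $r$ is at least half the diameter of $V$. After a translation they are $0$ and $w$, with $|w|=r$. Then
$$
V\subset\overline{B_{2r}},\qquad\ell\le4r,\qquad r\le R.
$$
For an isometry $T$ and $L\ge r$, put $N_L(T)=\|\psi\circ T-\psi\|_{L^2(B_L)}$.

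\emph{Rotations.} Let $T$ be a rotation by an angle $\theta\ge0$ about an axis through $p$, where $p\in\{0,w\}$. We have $B_L\subset B_{2L}(p)$, and the larger ball is invariant under rotations about $p$. Integrating the derivative of $\psi$ along the rotation and using Minkowski's inequality, we get
\begin{equation}\label{rot}
N_L(T)\le\theta\,\|(v-p)\times\nabla\psi\|_{L^2(B_{2L}(p))}\le C\theta L^{3/2}\lambda^{1/2}.
\end{equation}
Such a rotation maps $B_L$ into $B_{3L}$. Hence $N_L(T'\circ T)\le N_{3L}(T')+N_L(T)$ for every isometry $T'$.

\emph{Translations.} Let $O$ be a rotation about an axis through $0$. The map $v\mapsto w+O^{-1}(v-w)$, followed by $O$, is the translation by $Ow-w$. Given a unit vector $n\perp w$, there are rotations $O_\pm$ by the angle $\theta$ with $O_\pm w=w\cos\theta\pm rn\sin\theta$. The vectors $h_\pm=O_\pm w-w$ satisfy
$$
h_+-h_-=2r\sin\theta\;n,\qquad h_++h_-=-2(1-\cos\theta)\,w.
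$$
Now let $|h|\le r$, and split $h$ into its components perpendicular and parallel to $w$. We see that the translation $T_h$ by $h$ is a composition of eight rotations about axes through $0$ or $w$, with angles at most $C(|h|/r)^{1/2}$. We apply \eqref{rot} to each of them. A longer translation is divided into $\lceil|h|/r\rceil$ equal steps. In this way we obtain
\begin{equation}\label{trans}
N_L(T_h)\le C\Big(\Big(\frac{|h|}r\Big)^{1/2}+\frac{|h|}r\Big)L^{3/2}\lambda^{1/2}\qquad\text{for } L\ge r,\ |h|\le L.
\end{equation}

\emph{Averages.} Let $m_s(v)$ be the mean of $\psi$ over $B_s(v)$. For $v\in V$, use the Cauchy--Schwarz inequality and \eqref{trans} with $L=3\max\{r,s\}$. This gives
$$
|m_s(v)-m_{2s}(v)|\le Cs^{-3/2}\sup_{|h|\le3s}N_L(T_h)\le C\Big(\frac rs+\frac sr\Big)\lambda^{1/2}.
$$
Similarly,
$$
\frac1{|V|}\int_Vdv~|\psi-m_\ell|\le\ell^{-3/2}\sup_{|h|\le\ell}N_{4r}(T_h)\le C\,\frac r\ell\,\lambda^{1/2}.
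$$
Let $J\ge0$ be the least integer with $2^J\ell\ge R$. Then $m_{2^J\ell}\le2R^3/|B_R|<\frac12$ everywhere, while $\psi=1$ on $V$. We sum the first estimate over $s=2^j\ell$, $0\le j<J$, average over $V$, and add the second. The result is
$$
\frac12\le C\Big(\frac r\ell+\frac Rr\Big)\lambda^{1/2}\le C\,\frac R\ell\,\lambda^{1/2}.
$$
Since $|V|=\ell^3$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:conc}]
Let $P=\{f>\Lambda\}$. The integrand in \eqref{Ddef} is symmetric and non-negative. We keep only the pairs with exactly one point in $P$, expand the square, and discard one non-negative term:
$$
D(f)\ge\int_Pdv_*\int_{P^c}dv~a^{ij}(v-v_*)\big\{g_*\,\xi_i\xi_j-2\,\partial_if\,(\partial_jf)_*\big\}.
$$
The cross term is computed by \eqref{delta} with $p=\min\{f,\Lambda\}$ and $q=(f-\Lambda)_+$. It equals $-2\int pq\ge-2\Lambda\rho$.

Now take $\psi=\min\{1,(2f/\Lambda-1)_+\}$. Then $\psi=1$ on $P$, and
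$$
|\{\psi>0\}|\le2\rho/\Lambda\le2R^3.
$$
Where $\Lambda/2<f<\Lambda$ we have $\nabla\psi=2\Lambda^{-1}\sqrt g\,\xi$ and $g\le2\Lambda^2$. Elsewhere $\nabla\psi=0$ almost everywhere. Since $g\ge f^2$, it follows that
\begin{equation}\label{weighted}
\int_Pdw~f(w)^2\cE(w)\le8\big(D(f)+2\Lambda\rho\big).
\end{equation}
On the other hand, Lemma \ref{lem:geom} applies to the sets $\{w\in U:\cE(w)<1/t\}$. It gives
\begin{equation}\label{recip}
\int_U\frac{dw}{\cE(w)}\le\int_0^\infty dt~\min\{|U|,CR^3t^{-3/2}\}\le CR^2|U|^{1/3}.
\end{equation}
The theorem follows from \eqref{weighted}, \eqref{recip} and the Cauchy--Schwarz inequality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ineq}]
If $f(v)$ is replaced by $f(v/\lambda)$, then $\rho$, $e$ and $D$ are multiplied by $\lambda^3$, $\lambda^5$ and $\lambda^3$. The statement is invariant under this scaling and under translations. So we may assume that
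\begin{equation}\label{normal}
\int dv~f=1,\qquad e=\int dv~|v|^2f\le\tau c_*.
\end{equation}

\emph{Step 1: very low temperature.} Write $e=r^2$, so that $\int_{B_{2r}}f\ge\frac34$. For a small absolute constant $\eta>0$, put
$$
\Lambda=\eta r^{-3},\qquad R=\eta^{-1/3}r,\qquad U=B_{2r}\cap\{f>\Lambda\}.
$$
Then $R\ge4r$ and $\int_Uf\ge\frac34-\Lambda|B_{2r}|\ge\frac12$. If $e\le\eta^{2/3}$, then $\Lambda\ge1$, and Theorem \ref{thm:conc} gives
$$
\frac14\le C\eta^{-2/3}r^3D(f)+C\eta^{1/3}.
$$
We fix $\eta$ so small that the last term is at most $\frac18$. Then $D(f)\ge ce^{-3/2}$ whenever $e\le\eta^{2/3}$.

It now suffices to show that $D$ has a positive lower bound on the class \eqref{normal}. Suppose instead that $f_n$ satisfies \eqref{normal} and $D(f_n)\to0$.

\emph{Step 2: no mass is lost.} By Theorem \ref{thm:conc} with $\Lambda=1$, for $R\ge1$ and every measurable $U$,
$$
\int_Udv~f_n\le|U|+CR|U|^{1/6}+CR^{-2}.
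$$
The last term bounds the mass outside $B_{R/2}$. So the sequence $f_n$ is uniformly integrable and tight.

Set $y_n=f_n/(1+f_n)$, so that $0\le y_n\le\min\{1,f_n\}$. Along a subsequence, $y_n$ converges weakly in $L^1$ and weakly-$*$ in $L^\infty$ to some $y$ with $0\le y\le1$. By uniform integrability there is a $\Lambda$ such that $\int_{\{f_n\le\Lambda\}}f_n\ge\frac12$ for all $n$. Hence $\int y_n\ge\frac1{2(1+\Lambda)}$, and $y\not\equiv0$.

\emph{Step 3: strong convergence.} We have $\nabla y_n=(y_n/\sqrt{g_n})\,\xi_n$ and $y_n/\sqrt{g_n}\le1$ on $\{f_n>0\}$. Define
$$
Z_n(v,w)=(v-w)\times\big(y_n(w)\nabla y_n(v)-y_n(v)\nabla y_n(w)\big).
$$
Then $|Z_n|\le|(v-w)\times\Phi_n(v,w)|$, with $\Phi_n$ as in \eqref{Ddef}. Therefore
$$
\iint dv\,dw~\frac{|Z_n|^2}{|v-w|^3}\le16\pi D(f_n),
$$
and $Z_n\to0$ in $L^2_{\rm loc}(\R^6)$.

We recover $\nabla y_n$ by integrating $Z_n$ against test functions in $w$, following an idea of Desvillettes \cite{D}. Choose smooth bump functions $\chi_1,\chi_2,\chi_3\ge0$ around three non-collinear points of the support of $y$. If their supports are small enough, then the measures $\chi_ly\,dw$ have masses $m_l>0$ and non-collinear barycentres $w_l$. The corresponding quantities $m_{l,n}$ and $w_{l,n}$ for $y_n$ converge to these. An integration by parts gives
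\begin{multline}\label{solve}
\int dw~\chi_l(w)Z_n(v,w)=m_{l,n}\,(v-w_{l,n})\times\nabla y_n(v)\\
+y_n(v)\int dw~y_n(w)\,(v-w)\times\nabla\chi_l(w).
\end{multline}
For each $v$, the linear map $\omega\mapsto\big((v-w_l)\times\omega\big)_{l=1,2,3}$ is injective, because the $w_l$ are not collinear. It therefore has a left inverse depending smoothly on $v$. On any bounded set of $v$, the maps with $w_{l,n}$ in place of $w_l$ have uniformly bounded left inverses for large $n$. So \eqref{solve} shows that $\nabla y_n$ is bounded in $L^2_{\rm loc}$. By Rellich's theorem, along a further subsequence, $y_n\to y$ almost everywhere and weakly in $H^1_{\rm loc}$.

\emph{Step 4: the limit.} Passing to the limit in \eqref{solve} and applying the left inverse, we find that $\nabla y=y\,\Xi$ for a smooth vector field $\Xi$. Thus $y$ is smooth. It solves a linear differential equation along every line and is not identically zero, so $y>0$ everywhere.

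Next, $Z_n\to0$ implies that $\Xi(v)-\Xi(w)$ is parallel to $v-w$ for all $v,w$. Adding these differences around a non-degenerate triangle shows that the factor of proportionality is the same on all three sides. Hence the factor is constant, and $\nabla\log y=\Xi$ is a multiple of $v$ plus a constant vector. Since $y$ is integrable and $y\le1$, we conclude that
$$
y=ze^{-\beta|v-u|^2},\qquad\beta>0,\quad0<z\le1.
$$

So $f_n=y_n/(1-y_n)$ converges almost everywhere to a distribution $\mu$ of the form \eqref{BE}. By Step 2 and Vitali's theorem, $\mu$ has mass one. By Fatou's lemma its thermal energy is at most $\tau c_*<c_*$. This contradicts \eqref{BEbound}.
\end{proof}

\section{The Implications}\label{sec:impl}

We now prove the bounds on $T_*$ in Theorem \ref{thm:main}. Let $\rho(t,x)$ and $e(t,x)$ be the mass and thermal energy of $f(t,x,\cdot)$, so that $\int dx~e\le K$. For $\sigma<1$, define the cold region at time $t$ by
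$$
\Omega=\{x:\rho>0,\ e\le\sigma c_*\rho^{5/3}\},
$$
and split the density into $\rho^c=\rho\mathbf 1_\Omega$ and $\rho^h=\rho-\rho^c$. Outside $\Omega$ we have $e\ge\sigma c_*\rho^{5/3}$, and so
\begin{equation}\label{hot}
\sigma c_*\int dx~(\rho^h)^{5/3}\le K.
\end{equation}
On $\Omega$ we write $\rho^{7/5}=(\rho^{7/2}e^{-3/2})^{2/5}e^{3/5}$. Then \eqref{Hthm}, Theorem \ref{thm:ineq} and H\"older's inequality give, for almost every $t$,
\begin{equation}\label{cold}
\frac{dS}{dt}\ge c(\sigma)\int_\Omega dx~\frac{\rho^{7/2}}{e^{3/2}}\ge c(\sigma)K^{-3/2}\Big(\int dx~(\rho^c)^{7/5}\Big)^{5/2}.
\end{equation}
It remains to show that the cold region never loses its mass.

\subsection*{The case $\kappa\ge0$}
Here $K\le H\le\tau c_*M^{5/3}$. Take $\sigma=(1+\tau)/2$. The torus has volume one, so \eqref{hot} gives
$$
\int dx~\rho^h\le\Big(\int dx~(\rho^h)^{5/3}\Big)^{3/5}\le\Big(\frac\tau\sigma\Big)^{3/5}M.
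$$
Hence $\int\rho^c\ge\delta M$ with $\delta=1-(\tau/\sigma)^{3/5}>0$. By \eqref{cold} and Jensen's inequality,
$$
\frac{dS}{dt}\ge c(\sigma)(\delta M)^{7/2}H^{-3/2}.
$$
But $0\le S\le CH^{3/5}$ by \eqref{Sbound}. Therefore $T_*\le C(\tau)H^{21/10}M^{-7/2}$, which is part (1).

\subsection*{The case $\kappa<0$}
Now $K$ need not stay bounded. Constants in this case may depend on $M$, $H$ and $\kappa$. For $n\ge0$ with $\int n\le M$, the Sobolev and H\"older inequalities give
\begin{equation}\label{interp}
W(n)\le C\|n\|_{6/5}^2,\qquad\|n\|_{6/5}^2\le C\|n\|_{5/3}^{5/6},\qquad\|n\|_{6/5}^2\le C\Big(\int n^{7/5}\Big)^{5/6}.
\end{equation}
Put $N=1+\|\rho\|_{6/5}$. Then $K=H+|\kappa|W(\rho)\le CN^2$.

We claim that there are $\sigma<1$ and $\delta>0$ such that every non-negative $f\in\cS$ with mass $M$ and energy $H$ satisfies
\begin{equation}\label{claim}
\|\rho^c\|_{6/5}\ge\delta N.
\end{equation}
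If not, there is a sequence along which $\sigma\to1$ and $\|\rho^c\|_{6/5}/N\to0$. Then eventually $N\le2(1+\|\rho^h\|_{6/5})$, and \eqref{hot} and \eqref{interp} give
$$
\|\rho^h\|_{5/3}^{5/3}\le CN^2\le C\big(1+\|\rho^h\|_{5/3}^{5/6}\big).
$$
Thus $\|\rho^h\|_{5/3}$ and $N$ are bounded, and $\|\rho^c\|_{6/5}\to0$. The function $n=\rho^h+\int\rho^c$ has mass $M$. Using it in the definition of $H_c$, and using \eqref{hot}, we get
$$
H_c(M)\le c_*\int n^{5/3}+\kappa W(n)=\sigma c_*\int(\rho^h)^{5/3}+\kappa W(\rho)+o(1)\le H+o(1).
$$
This contradicts $H<H_c(M)$ and proves \eqref{claim}.

By \eqref{claim} and \eqref{interp}, $\int(\rho^c)^{7/5}\ge cN^{12/5}$. So \eqref{cold} gives $dS/dt\ge cN^3$. By \eqref{Sbound} we also have $1+S\le CN^{6/5}$. Therefore
$$
\frac{dS}{dt}\ge c(1+S)^{5/2}.
$$
Since $S\ge0$ is finite on $[0,T_*)$, it follows that $T_*\le2/(3c)$. This is part (2).

\section{Local solutions and the nature of the singularity}\label{sec:local}

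It remains to construct the solution and to prove part (3) of Theorem \ref{thm:main}. The methods in this section are standard for the Landau equation; compare \cite{HS,GH}. By \eqref{nondiv}, equation \eqref{model} reads $\cM f=gf$, where
$$
\cM=\partial_t+v\cdot\nabla_x-A^{ij}\partial_i\partial_j-B^i\partial_i,
$$
$$
A=a*g\ge0,\qquad B=\nabla G*f^2-2f\,\nabla G*f-E.
$$
Convolution with $|v|^{-1}$ or $|v|^{-2}$ maps functions bounded by $\la v\ra^{-4}$ to bounded functions. Also $\|\partial^\alpha E\|_\infty\le C\|\partial^\alpha\rho\|_\infty$. Hence $f\mapsto(A,B,g)$ is Lipschitz from bounded sets for the norm $\|\cdot\|_{0,4}$ into $L^\infty$. Moreover, for $k\ge1$,
\begin{equation}\label{coef}
\|(A,B,g)\|_{C^k_{x,v}}\le C(\|f\|_{k-1,4})\,\big(1+\|f\|_{k,4}\big).
\end{equation}

\subsection{Existence and uniqueness}
Fix smooth coefficients $A\ge0$, $B$, $g$ with bounded derivatives. Since $|\cM\la v\ra^{-m}|\le C\la v\ra^{-m}$, the maximum principle shows that a rapidly decaying $u$ with $\cM u\le F$ satisfies
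\begin{equation}\label{maxp}
\|u_+(t)\|_{0,m}\le e^{Ct}\Big(\|u_+(0)\|_{0,m}+\int_0^tds~\|F_+(s)\|_{0,m}\Big).
\end{equation}
Here $C$ depends only on $m$ and $\|(A,B)\|_\infty$.

If $\cM u=gu$, we apply \eqref{maxp} to $w_k=\sum_{|\alpha|\le k}(\partial^\alpha u)^2$. This function satisfies
\begin{equation}\label{bern}
\cM w_k=2\sum_{|\alpha|\le k}\partial^\alpha u\,\big(\partial^\alpha(gu)+[\cM,\partial^\alpha]u\big)-2\sum_{|\alpha|\le k}A^{ij}\,\partial_i\partial^\alpha u\,\partial_j\partial^\alpha u.
\end{equation}
Let $\partial$ denote any first derivative in $x$ or $v$. The only terms in the commutator which can contain $k+1$ derivatives of $u$ are $(\partial A^{ij})\partial_i\partial_j\partial^\gamma u$ with $|\gamma|\le k-1$. Suppose that
\begin{equation}\label{olein}
|(\partial A^{ij})Y_{ij}|^2\le C_1A^{ij}Y_{il}Y_{jl}\quad\text{for all symmetric matrices }Y.
\end{equation}
Then these terms are absorbed by the last sum in \eqref{bern}, at the cost of $CC_1w_k$. By Oleinik's inequality \cite[Lemma 3.2.3]{SV}, \eqref{olein} holds for every $A\ge0$, with $C_1=C\|\nabla^2_{x,v}A\|_\infty$. Consequently, for $k\ge2$,
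\begin{equation}\label{lin}
\|u(t)\|_{k,m}\le C_k\|u(0)\|_{k,m}\exp\Big(C_{k,m}\,t\,\big(1+\sup_{[0,t]}\|(A,B,g)\|_{C^k}\big)\Big).
\end{equation}
These bounds are uniform if we add a small multiple of $\triangle_{x,v}$ and smoothly truncate the coefficient $v$ of $\nabla_x$ at large velocities. Passing to the limit, we solve the linear problem in $\cS$. By \eqref{maxp}, the solution is non-negative when its initial value is.

Now let $f^0=f_0$, and let $f^{n+1}$ solve the linear problem with initial value $f_0$ and the coefficients of $f^n$. By \eqref{coef} and \eqref{lin}, the norms $\|f^n\|_{2,4}$ are uniformly bounded on an interval $[0,T_0]$, where $T_0$ depends only on $\|f_0\|_{2,4}$. By \eqref{lin}, so are the norms $\|f^n\|_{2,m}$ for every $m$.

Let $k\ge3$, and suppose that all the norms of order $k-1$ are uniformly bounded on $[0,T_0]$. In the terms of \eqref{bern} that are not absorbed, a coefficient differentiated $k$ times multiplies at most two derivatives of $u$. So for $m\ge4$,
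$$
\|f^{n+1}(t)\|_{k,m}^2\le C+C\int_0^tds~\big(\|f^n(s)\|_{k,m}^2+\|f^{n+1}(s)\|_{k,m}^2\big).
$$
Gronwall's inequality and induction on $k$ bound every norm on $[0,T_0]$, uniformly in $n$.

Finally, \eqref{maxp} applied to differences gives
$$
\|(f^{n+1}-f^n)(t)\|_{0,4}\le C\int_0^tds~\|(f^n-f^{n-1})(s)\|_{0,4}.
$$
So $f^n$ converges in this norm, and by interpolation in $\cS$, to a solution. The same estimate proves uniqueness. Since $T_0$ depends only on $\|f_0\|_{2,4}$, the norm $\|f(t)\|_{2,4}$ is unbounded on $[0,T_*)$ whenever $T_*<\infty$.

\subsection{Blow-up of the weighted norm}
We use two known estimates for linear equations. Let $Q_r=(-r^2,0]\times B_{r^3}\times B_r$. Suppose that $\lambda^{-1}I\le\tilde A\le\lambda I$ and $|\tilde B|+|\tilde g|\le\lambda$ in $Q_1$, and let $u$ be smooth.
\begin{itemize}
\item[(a)] If $(\partial_t+v\cdot\nabla_x)u=\partial_i(\tilde A^{ij}\partial_ju)+\tilde B^i\partial_iu+\tilde gu$ in $Q_1$, then $\|u\|_{C^\theta(Q_{1/2})}\le C\|u\|_{L^\infty(Q_1)}$. The constants $\theta\in(0,1)$ and $C$ depend only on $\lambda$ \cite{GIMV}.
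\item[(b)] If $(\partial_t+v\cdot\nabla_x)u=\tilde A^{ij}\partial_i\partial_ju+\tilde B^i\partial_iu+\tilde gu$ in $Q_1$, and the coefficients have $C^\theta$ norm at most $\lambda$, then $\|\nabla_v^2u\|_{L^\infty(Q_{1/2})}\le C(\lambda,\theta)\|u\|_{L^\infty(Q_1)}$. This is the interior Schauder estimate \cite{IM}.
\end{itemize}

Assume that $f_0>0$, that $T=T_*<\infty$, and that $\|f\|_{0,4}$ is bounded on $[0,T)$. We show that $\|f\|_{2,4}$ is then bounded, which is a contradiction.

\emph{Decay and ellipticity.} The coefficients $A,B,g$ are bounded. By \eqref{maxp}, every norm $\|f\|_{0,m}$ is bounded on $[0,T)$. Put
$$
C_0=\sup|\cM\la v\ra|,\qquad R=C_0T+3,\qquad\delta=\min_{x,\,|v|\le R}f_0>0.
$$
The function $\delta R^{-1}(R-\la v\ra-C_0t)$ is a subsolution for $\cM$, and $\cM f\ge0$. It lies below $f$ at $t=0$ and for $|v|\ge R$. Hence $f\ge\delta/R$ for $|v|\le1$ and $t<T$.

Define the symmetric matrix $\Theta(v)$ by $\omega\cdot\Theta(v)\omega=\la v\ra^{-3}(|\omega\times v|^2+|\omega|^2)$. Recall that $\omega\cdot a(z)\omega=|\omega\times z|^2/(8\pi|z|^3)$. Integrating over $B_1$ gives the first inequality below. Splitting the convolution at distance $\la v\ra/2$ from $v$ gives the second:
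\begin{equation}\label{ellip}
a*\mathbf 1_{B_1}\ge c\,\Theta,\qquad a*\la\cdot\ra^{-6}\le C\Theta.
\end{equation}
Therefore $c\,\Theta\le A\le C\Theta$ on $[0,T)$.

\emph{Velocity derivatives.} We use the change of variables of \cite{CSS,HS}. Fix $z_0=(t_0,x_0,v_0)$ with $t_0\ge T/2$. For an exponent $p\ge2$, set
$$
\Gamma=\Theta(v_0)^{1/2},\qquad\sigma=\min\{1,\sqrt T/2\}\la v_0\ra^{-p},
$$
$$
u(t,x,v)=f(t_0+\sigma^2t,\ x_0+\sigma^3\Gamma x+\sigma^2tv_0,\ v_0+\sigma\Gamma v).
$$
Note that $\|\Gamma\|\le1$ and $\|\Gamma^{-1}\|\le\la v_0\ra^{3/2}$. The function $u$ solves the equation in (b), with coefficients $\Gamma^{-1}A\Gamma^{-1}$, $\sigma\Gamma^{-1}B$ and $\sigma^2g$. Since $\Theta(v)$ is comparable to $\Theta(v_0)$ for $|v-v_0|\le1$, these coefficients are bounded and elliptic uniformly in $z_0$. Since $\partial_jA^{ij}=\partial_iG*g$ is bounded, the equation also has the form required in (a).

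Apply (a) with $p=2$. We have $\|u\|_{L^\infty(Q_1)}\le C_m\la v_0\ra^{-m}$ for every $m$, and the change of variables costs only a fixed power of $\la v_0\ra$. So for every $m$,
$$
|f(z)-f(z_0)|\le C_m\la v_0\ra^{-m}|z-z_0|^\theta
$$
whenever $|z-z_0|\le1$ and both times lie in $[T/2,T)$. It follows that $A$, $B$ and $g$ are bounded in $C^\theta_{t,x,v}$ on this time interval.

Now let $t_0\ge3T/4$ and $p=1+3/\theta$. The rescaled coefficients have H\"older seminorms at most $C\la v_0\ra^3(\sigma\la v_0\ra)^\theta\le C$, so (b) applies. We conclude that $\|\nabla_v^2f\|_{0,m}$ is bounded on $[0,T)$ for every $m$. By interpolation, so is $\|\nabla_vf\|_{0,m}$.

\emph{The remaining derivatives.} We use \eqref{bern} with $u=f$. For $k=1$, the differentiated coefficients multiply only $f$, $\nabla_vf$ and $\nabla_v^2f$, which are already bounded with all weights. By \eqref{coef} and \eqref{maxp} we get a linear Gronwall inequality, and $\|f\|_{1,m}$ is bounded for every $m$.

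In particular $|\partial g|\le C\la v\ra^{-6}$, and \eqref{ellip} gives $-CA\le\partial A\le CA$. Thus $\partial A=A^{1/2}XA^{1/2}$ for a bounded matrix $X$, and \eqref{olein} holds with $C_1$ uniform on $[0,T)$. For $k=2$, the twice differentiated coefficients again multiply only $f$, $\nabla_vf$ and $\nabla_v^2f$. The Gronwall inequality is again linear, and $\|f\|_{2,4}$ is bounded. This contradiction proves the first assertion of part (3).

\subsection{Blow-up of the maximum}
Let $\kappa=0$, and suppose that $f\le\Lambda$ on $[0,T_*)$. Following Golding and Henderson \cite{GH} (see also \cite{GHS}), we compare $f$ with a polynomial barrier. Let
$$
\phi=\Lambda\big(P(t)/|v|\big)^4,\qquad P(t)=P_0e^{C_2t},
$$
where $P_0$ is so large that $f_0<\phi$ at $t=0$.

Suppose that $f$ touches $\phi$ for the first time at $(t,x,v)$. Then $|v|\ge P$. At this time $f\le\min\{\Lambda,\phi\}$ everywhere, so $|A|\le CP^2$, $|B|\le CP$ and $g\le C$, with $C$ depending only on $\Lambda$. At the point of contact we therefore have
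$$
4C_2\phi\le\partial_tf\le A^{ij}\partial_i\partial_j\phi+B^i\partial_i\phi+g\phi\le C\Big(\frac{P^2}{|v|^2}+\frac P{|v|}+1\Big)\phi\le3C\phi.
$$
This is impossible if $C_2$ is large. Hence $\|f\|_{0,4}$ is bounded on $[0,T_*)$, contrary to the previous subsection.

So $Y(t)=1+\|f(t)\|_{L^\infty}$ is unbounded as $t\uparrow T_*$. The maximum principle and \eqref{nondiv} give $Y'\le Y^3$ almost everywhere. Thus $Y(t)^{-2}\le Y(t')^{-2}+2(t'-t)$ for $t<t'<T_*$. Letting $t'\uparrow T_*$ along a sequence on which $Y(t')\to\infty$ gives the lower bound in part (3). This completes the proof of Theorem \ref{thm:main}. \qed

\end{document}
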